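# Frobenius traces, Hilbert symbols and binary quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field whose completions above $2$ all have degree at least $4$ over $\mathbb Q_2$, for instance any field containing a primitive fifth or eighth root of unity. We prove that for 100% of the monic quintics $f$ over the integers of $K$, the genus two curve $Y^2=f(X)$ has Frobenius trace zero at infinitely many primes. Over an arbitrary number field we prove the same for 100% of the quintics satisfying a condition at the places above $2$. Almost all of these Jacobians have endomorphism ring $\mathbb Z$, and no real place is needed. The proof applies Hilbert reciprocity to the equations of Humbert surfaces at two curves at once.

## 1. Introduction

Let $K$ be a number field with ring of integers $O$. For a place $v$ let $K_v$ be the completion, $G_v=\mathrm{Gal}(\bar K_v/K_v)$, and $(\ ,\ )_v$ the quadratic Hilbert symbol. For finite $v$ let $O_v$ and $\mathbb F_v$ be the valuation ring and the residue field. We call $v$ dyadic if $v\mid2$, and odd otherwise.

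We identify $f=X^5+a_1X^4+\cdots+a_5$ with $(a_1,\dots,a_5)$ and write $\Delta$ for its discriminant. Put
$$U=\operatorname{Spec}\mathbb Z[\tfrac12][a_1,\dots,a_5,\Delta^{-1}].$$
For a point $f$ of $U$ let $C_f$ be the genus two curve $Y^2=f(X)$ and $J_f$ its Jacobian. Every genus two curve over $K$ with a rational Weierstrass point is $C_f$ for some $f\in O^5$. For odd $v\nmid\Delta(f)$ the Frobenius trace is
$$t_v(f)=\#\mathbb F_v+1-\#C_f(\mathbb F_v).$$
Densities in $O^5$ are taken along growing balls for a fixed norm on $(K\otimes\mathbb R)^5$. "Almost all" means outside a set of density zero.

Lang and Trotter [LT] predicted how often an elliptic curve has a given Frobenius trace. Elkies [E1, E2] proved, by applying quadratic reciprocity to class polynomials, that an elliptic curve over a field with a real place has infinitely many supersingular primes. His argument has been carried over to Shimura curves in [BG], [LMPT] and [Che].

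The Lang–Trotter problem in higher genus is discussed in [Ka] and [CDSS]. For abelian surfaces with endomorphism ring $\mathbb Z$, upper bounds are proved in [CDSS]. We know of no published result giving infinitely many primes of trace zero for such a surface. The intersection method of [Cha] and [SSTT] produces primes with extra endomorphisms, but it does not control how Frobenius acts on them.

In this paper we prove the following results.

**(1.1)** *If $[K_v:\mathbb Q_2]\ge4$ for every dyadic $v$, then for almost all $f\in O^5$ there are infinitely many $v$ with $t_v(f)=0$.*

**(1.2)** *For arbitrary $K$, the same holds for almost all $f$ with the following property. At each dyadic $v$ with $[K_v:\mathbb Q_2]\le3$, either $J_f$ does not have potentially supersingular reduction, or the Galois group of $f$ over $K_v$ contains no 4-cycle.*

**(1.3)** *In both cases the primes $v$ can be chosen so that $f$ has an irreducible quartic factor modulo $v$.*

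The hypothesis of (1.1) holds for every cyclotomic field other than $\mathbb Q$, $\mathbb Q(\zeta_3)$, $\mathbb Q(i)$ and $\mathbb Q(\zeta_7)$, and it passes to finite extensions. We have not removed the condition in (1.2), and the proof does not decide the question for a prescribed curve.

The idea of applying reciprocity to the equation of a special divisor is due to Elkies. In genus two we cannot evaluate the resulting symbols at the bad places. We show instead that they agree for two nearby curves, uniformly in the divisor. A prime of trace zero then takes over the role of the real place.

## 2. Basic lemmas

Let $A$ be a principally polarized abelian surface over a field $k$, and let $\dagger$ denote adjoints for the polarization. Let $L(A)$ be the lattice of $x\in\operatorname{End}(A_{\bar k})$ with $x^\dagger=x$ and trace zero. Then $x^2=Q(x)$ for a positive definite quadratic form $Q$; see [KR].

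For $\ell\ne\operatorname{char}k$ the same conditions define a five-dimensional quadratic space $V_\ell(A)\subset\operatorname{End}(T_\ell A)\otimes\mathbb Q$. The Galois group acts on it by conjugation, with determinant $1$. We say that $g$ *negates* $x$ if $gxg^{-1}=-x$.

We call $x\in L(A)$ *admissible* if $(1+x)/2$ is an endomorphism and $Q(x)\equiv5\pmod 8$. The letter $D$ always denotes a positive integer congruent to $5$ modulo $8$.

Recall that $J_f[2]$ consists of the even sets of Weierstrass points modulo complements. The Weil pairing $e$ is the parity of the intersection. This identifies $\mathrm{Sp}_4(\mathbb F_2)$ with $S_6$, and the Galois group acts through the stabilizer $S_5$ of $\infty$.

**Lemma 2.1.** *Let $f\in U(k)$, $T=T_2J_f$ and $g\in\mathrm{Gal}(k^{\rm sep}/k)$. Let $x\in V_2(J_f)$ satisfy $x\equiv1\pmod{2\operatorname{End}T}$.*

(i) *If $Q(x)\equiv5\pmod8$ and $g$ fixes $x$, then $g$ permutes the roots of $f$ evenly.*

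(ii) *If $g$ negates $x$, then $Q(x)\equiv5\pmod 8$, $g$ acts on the roots as a 4-cycle, and $g$ has trace zero on $T$. The vectors of $V_2(J_f)$ negated by $g$ form a plane with basis $x,xs$, where $s=g-g^\dagger$.*

*Proof.* Put $w=(1+x)/2$, so that $w^2-w=(Q(x)-1)/4\in\mathbb Z_2$.

(i) Here $w$ makes $T/2T$ a plane over $\mathbb F_4$, and $e$ is the trace of an alternating $\mathbb F_4$-bilinear form. So $g$ acts through $\mathrm{SL}_2(\mathbb F_4)$. This group is perfect and therefore lies in $A_6$.

(ii) We have $w+gwg^{-1}=1$. Suppose $Q(x)\equiv1\pmod8$. Then $w$ is a self-adjoint idempotent modulo $2$, so $g$ exchanges two orthogonal nondegenerate planes. These planes correspond to complementary triples of Weierstrass points. This is impossible, since $g$ fixes $\infty$.

Hence $Q(x)\equiv5\pmod 8$, and $g$ is conjugate-linear on the $\mathbb F_4$-plane $T/2T$. In particular it has even order there. If an odd power $h$ of $g$ were an involution on $T/2T$, then for all $t$ we would have
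$$e(t,ht)=e(wt,ht)+e(hwht,ht)=e(wt,ht)+e(ht,wt)=0.$$
But $e(t,ht)=1$ for $t=\{r,\infty\}$, where $r$ is a root moved by $h$. So the order is divisible by $4$, and $g$ is a 4-cycle.

The trace vanishes because $x^{-1}gx=-g$. The classes $\{r,\infty\}$ of the four moved roots form a basis of $T/2T$. Thus $T$ is a cyclic $\mathbb Z_2[g]$-module, and the commutant of $g$ is $\mathbb Q_2[g]$, of dimension $4$.

Put $u=g+g^\dagger\in V_2(J_f)$. Both $u^2$ and $s^2=u^2-4gg^\dagger$ are scalars, so $1,s,u,us$ is a basis of $\mathbb Q_2[g]$. Hence $x,xs,xu,xus$ is a basis of the endomorphisms anticommuting with $g$. All four have trace zero. The first two are self-adjoint and the last two are skew. ∎

Let $R$ be a discrete valuation ring, let $f\in U(R)$, and let $\bar f$ be its reduction. For $x\in L(J_{\bar f})$ let $m(x)$ be the supremum of the $n$ such that $x$ lifts to an endomorphism of $J_f$ over $R^{\rm sh}/\mathfrak m^n$.

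**Lemma 2.2** (compare [KR]). *There is a polynomial $\Psi_D\in\mathbb Z[\frac12][a_1,\dots,a_5]$, not divisible by $\Delta$, such that for all such $R$ and $f$,*
$$\operatorname{ord}\Psi_D(f)=\sum_{\pm x}m(x).\tag{2.1}$$
*The sum is over the pairs $\pm x$ of admissible elements of $L(J_{\bar f})$ with $Q(x)=D$. Over a field, $\Psi_D(f)=0$ if and only if $L(J_f)$ contains such an element.*

*Proof.* These endomorphisms are parametrized by a finite unramified $U$-scheme, on which $x\mapsto-x$ acts freely. Over a strict local ring of $U$ it is a disjoint union of closed subschemes, with one ideal $I_x$ for each $x$.

Let $\omega_1=dX/Y$ and $\omega_2=X\,dX/Y$. By Grothendieck–Messing theory [M], $x$ lifts across a square-zero ideal exactly when its action on the crystal preserves the Lagrangian plane spanned by $\omega_1,\omega_2$. The form $\langle x\,\cdot,\cdot\rangle$ is alternating, so this is the single condition
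$$\langle x\omega_1,\omega_2\rangle=0.\tag{2.2}$$
Applying this to $I_x/\mathfrak mI_x$ shows that $I_x$ is principal. It is nonzero, because the generic $J_f$ has endomorphism ring $\mathbb Z$. The products $\prod_{\pm x}I_x$ therefore define an effective Cartier divisor on $U$. The coordinate ring of $U$ is factorial, so this divisor has an equation $\Psi_D$. ∎

**Lemma 2.3.** *Suppose that $\operatorname{ord}\Psi_D(f)$ is finite and odd, and that $\Delta(\bar f)$ is not a square in the residue field $k$. Then some element of $\mathrm{Gal}(k^{\rm sep}/k)$ negates an admissible $x\in L(J_{\bar f})$ with $Q(x)=D$. In particular, the Galois group of $\bar f$ contains a 4-cycle.*

*Proof.* Choose $g$ acting as an odd permutation of the roots. It permutes the terms of (2.1), so it has an orbit of odd length $n$. Then $g^n$ is an odd permutation fixing a pair $\pm x$. Now apply Lemma 2.1. ∎

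In the next three lemmas $v$ is a finite place above $p$, and $f_0\in U(K_v)$. A *disc* is a closed polydisc in $U(\bar K_v)$.

**Lemma 2.4** ([Ki]). *Let $\ell\ne p$. For all $z$ in some disc about $f_0$ there are isomorphisms $T_\ell J_z\cong T_\ell J_{f_0}$ respecting the Weil pairing and the action of $\mathrm{Gal}(\bar K_v/K_v(z))$.*

*Proof.* On a small disc $J[\ell]$ is geometrically constant, so the geometric monodromy of $T_\ell J$ is a pro-$\ell$ group. A polydisc over $\mathbb C_p$ has trivial Picard group, and its units are $\ell$-th powers. It therefore has no connected cyclic étale cover of degree $\ell$, and the monodromy is trivial. ∎

**Lemma 2.5.** *There is a positive definite rational quadratic space $\Lambda$, on which $G_v$ acts through a finite group, with the following property. For every $\ell\ne p$, the space $\Lambda\otimes\mathbb Q_\ell$ is equivariantly isometric to the space of vectors of $V_\ell(J_{f_0})$ with finite orbit.*

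*Write $\Lambda_g$ for the subspace negated by $g\in G_v$. Then $\dim\Lambda_g\le4$. If $\dim\Lambda_g\ge3$, then $J_{f_0}$ has potentially good reduction to a supersingular surface $\bar A$, and $\Lambda=L(\bar A)\otimes\mathbb Q$.*

*Proof.* Pass to a Galois extension with split semistable reduction. Let $X^*$ be the character group of the toric part and $B$ the abelian part. By [G], the graded pieces of the rational Tate module are those given by $X^*$, $B$ and $(X^*)^\vee(1)$. They have distinct Frobenius weights. Monodromy identifies the outer two, up to twist, through a positive definite form on $X^*$.

By Tate's theorem [T], the endomorphisms commuting with an open subgroup of $G_v$ therefore form the algebra
$$\big(\operatorname{End}X^*\times\operatorname{End}B_{\bar{\mathbb F}_p}\big)\otimes\mathbb Q_\ell.$$
The Galois action, the trace and the involution are defined over $\mathbb Q$, independently of $\ell$, and the involution is positive. Let $\Lambda$ be the rational self-adjoint part of trace zero. Since $g$ has determinant $1$ on $V_\ell$, we have $\dim\Lambda_g\le4$.

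If $X^*\ne0$, then $\dim\Lambda\le2$. If the reduction is good but not supersingular, then $\dim\Lambda\le3$, with equality only when it is isogenous to the square of an ordinary elliptic curve. In that case the product of an orthogonal basis of $\Lambda$ generates the centre of the endomorphism algebra. A power of Frobenius also generates the centre, and a suitable power is fixed by $G_v$. So no $g$ negates all of $\Lambda$. ∎

**Lemma 2.6.** *Suppose that $J_{f_0}$ has potentially good reduction $\bar A$. On a small disc $\mathcal B$ about $f_0$ the reductions of all $J_z$ are identified with $\bar A$. If $f_0\in U(O_v)$, any radius less than $1$ will do.*

*There is an injective $\mathbb Q_p$-linear map $x\mapsto\lambda_x$ from $L(\bar A)\otimes\mathbb Q_p$ to the analytic functions on $\mathcal B$ with coefficients in a finite extension of $K_v$. We have $\lambda_x(z)=0$ if and only if $x$ lifts to a quasi-endomorphism of the $p$-divisible group of $J_z$.*

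*Proof.* After trivializing a level structure prime to $p$, a small disc maps into one residue disc of a fine moduli scheme. By [BO], $H^1_{\rm dR}(J_z)$ is then identified, horizontally in $z$, with a scalar extension of $H^1_{\rm cris}(\bar A)$. Put
$$\lambda_x(z)=\langle x\omega_1(z),\omega_2(z)\rangle.$$
This vanishes exactly when $x$ preserves the Hodge filtration, which is the condition for lifting.

Since $U$ dominates the moduli space of principally polarized surfaces, the Kodaira–Spencer isomorphism shows that these filtrations are Zariski dense among Lagrangian planes. Only scalars preserve all Lagrangian planes. A nonzero $x$ acts on crystalline cohomology as a nonzero endomorphism of trace zero, so $\lambda_x\neq0$. ∎

We call a quintic *nodal* if it has one double root and three simple roots.

**Lemma 2.7** ([Se, Chapter 13], [Z], [BBL, Lemma 3.3]).

(i) *Almost all $f\in O^5$ have Galois group $S_5$ over $K$. For these $f$ we have $\operatorname{End}(J_{f,\bar K})=\mathbb Z$.*

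(ii) *Consider the $f$ which are neither separable nor nodal modulo some prime of norm greater than $M$. Their upper density tends to $0$ as $M\to\infty$.*

Part (ii) is the Ekedahl sieve, applied to a closed locus of codimension two.

## 3. Determination of $(\Delta(f),\Psi_D(f))_v$

Throughout this section we assume $\Delta(f)\Psi_D(f)\ne0$, and we put
$$\beta_v(f,D)=(\Delta(f),\Psi_D(f))_v.$$

Let $v$ be odd and $f\in U(O_v)$. Let $\pi$ be the Frobenius endomorphism of $J_{\bar f}$, and let $M_v$ be the sublattice of $L(J_{\bar f})$ negated by $\pi$. We call $v$ *active* for $f$ if $M_v$ contains an admissible element. No other places are called active.

By Lemma 2.1, at an active place $t_v(f)=0$ and $\bar f$ has an irreducible quartic factor. Moreover $M_v$ has rank two, and $Q$ on $M_v\otimes\mathbb Q$ is a multiple of the norm form of the imaginary quadratic field $\mathbb Q(\pi-\pi^\dagger)$. Put
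$$\Theta_v(f,D)=\sum_{\substack{\pm x\in M_v\ \text{admissible}\\ Q(x)=D}}m(x),$$
and put $\Theta_v(f,D)=0$ if $v$ is not active.

We need two properties of $m$ at a place above $p$. The sets $\{x: m(x)\ge n\}$ are subgroups, and the linearity of (2.2) gives $m(px)\ge m(x)+1$. Hence
$$m(y+p^Nx)=m(y)\quad\text{for }N\ge m(y).\tag{3.1}$$

If $K_v=\mathbb Q_p$, then Grothendieck–Messing theory applies to the ideal $(p)$. It gives $m(x)=\operatorname{ord}_p\lambda_x(f)$, where $\lambda_x(f)\in W(\bar{\mathbb F}_p)$. For $x\in M_v$, the Frobenius of $W(\bar{\mathbb F}_p)$ changes the sign of $\lambda_x(f)$. Dividing by a unit with the same property, we obtain a linear form $\lambda:M_v\otimes\mathbb Z_p\to\mathbb Z_p$ with
$$m(x)=\operatorname{ord}_p\lambda(x).\tag{3.2}$$

**Theorem 3.1.** *If $v$ is odd and $f\in U(O_v)$, then $\beta_v(f,D)=(-1)^{\Theta_v(f,D)}$.*

*Proof.* If $\pi$ permutes the roots evenly, both sides are $1$. Otherwise $\beta_v(f,D)=(-1)^{\operatorname{ord}_v\Psi_D(f)}$, and only the $\pi$-orbits of odd length $n$ matter in (2.1).

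For $\pm x$ in such an orbit, Lemma 2.1 shows that $\pi^n$ negates $x$ and that $\pi$ is a 4-cycle. Consider $y\mapsto-\pi y\pi^{-1}$ on the integral lattice in the plane negated by $\pi^n$. This map has odd order, and its reduction modulo $2$ has order dividing $4$. It is therefore trivial modulo $2$, and hence trivial. So $x\in M_v$. ∎

The nodal quintics $(X-r)^2h(X)$ are parametrized by the open subscheme $\mathcal Y$ of $\mathbb A^4_{\mathbb Z[1/2]}$ where $h(r)\operatorname{disc}h$ is invertible. Its coordinate ring is factorial, and its group $\mathcal G$ of units modulo squares is finite.

**Theorem 3.2.** (i) *There is an element $c_D\in\mathcal G$ such that, for every odd $v$ and every $f\in O_v^5$ with nodal reduction,*
$$\beta_v(f,D)=\Big(\frac{c_D(\bar f)}{v}\Big)^{\operatorname{ord}_v\Delta(f)}.$$

(ii) *For real $v$, the symbol $\beta_v(f,D)$ depends only on $D$ and the sign of $\Delta(f)$.*

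*Proof.* (i) Let $R$ be the henselization of $\mathbb A^5_{\mathbb Z[1/2]}$ at a closed nodal point. Over $R$ the universal quintic is the product of a quadratic and a cubic, and $\Delta$ is a unit times the discriminant of the quadratic. So $\Delta$ is part of a regular system of parameters, and $R/\Delta R$ is a henselian local ring of $\mathcal Y$. The ring $R'=R[\sqrt\Delta]$ is regular local, hence factorial.

Let $\mathfrak p$ be a height one prime of $R$ at which $\Psi_D$ has odd order. The factorization excludes a 4-cycle over its residue field. By Lemma 2.3, $\mathfrak p$ splits in $R'$, so it is generated by a norm. Hence
$$\Psi_D=u\,N_{R'/R}(\gamma)\qquad\text{with }u\in R^\times.$$

Modulo $\Delta$ every norm is a square. Since the closed point was arbitrary, $\Psi_D|_{\mathcal Y}$ has even order along every divisor. It is thus $c_D$ times a square for a unit $c_D$, and $u/c_D$ is a square in $R/\Delta R$. Evaluating at $f$ gives $\beta_v(f,D)=(\Delta(f),u(f))_v$, which is the asserted value.

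(ii) The symbol is $1$ if $\Delta(f)>0$. The set $\{\Delta<0\}\subset\mathbb R^5$ is connected. If $\Psi_D$ took both signs there, it would have a zero of odd order on some line segment in this set. By Lemma 2.3, complex conjugation would then be a 4-cycle, which is absurd. ∎

Now let $v$ be any finite place. Say that $z\in U(\bar K_v)$ *reverses* $D$ if some element of $\mathrm{Gal}(\bar K_v/K_v(z))$ negates an admissible $x\in L(J_z)$ with $Q(x)=D$.

Call $f_0\in U(K_v)$ *regular* if there are a prime $\ell\ge5$ and a disc about $f_0$ such that no point of the disc reverses any $D$ with $\operatorname{ord}_\ell D$ odd.

**Theorem 3.3.** *Let $f_0$ be regular, with prime $\ell$. There is an open neighbourhood $\mathcal N\subset K_v^5$ of $f_0$, independent of $D$, such that $\beta_v(f,D)=\beta_v(f',D)$ whenever $f,f'\in\mathcal N$, both symbols are defined, and $\operatorname{ord}_\ell D$ is odd.*

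*Proof.* We restrict to a line, as in Faddeev's description of the Brauer group of $K_v(t)$. Shrink the disc so that $|\Delta(z)/\Delta(f_0)-1|<|4|$ on it, and let $\rho$ be its radius. Let $\mathcal N$ be given by $|f-f_0|<|4|\rho$. Then $\Delta(f)$ and $\Delta(f')$ differ by a square.

Assume $f\ne f'$. Let $\tau$ run over the zeros of $\Psi_D(f+t(f'-f))$ up to conjugacy, with multiplicities $e_\tau$. Then
$$\frac{\Psi_D(f')}{\Psi_D(f)}=\prod_\tau N_{K_v(\tau)/K_v}(1-\tau^{-1})^{e_\tau}.$$
A factor is a square if $e_\tau$ is even or $|\tau^{-1}|<|4|$.

In the remaining case $z=f+\tau(f'-f)$ lies in the disc. By Lemma 2.3, $\Delta(z)$ is a square in $K_v(z)=K_v(\tau)$, and hence so is $\Delta(f)$. Thus every factor is a norm from $K_v(\sqrt{\Delta(f)})$. ∎

**Theorem 3.4.** *A point $f_0\in U(K_v)$ is regular in each of the following cases:*

(i) *$v$ is odd;*

(ii) *$J_{f_0}$ does not have potentially supersingular reduction;*

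(iii) *the Galois group of $f_0$ over $K_v$ contains no 4-cycle.*

*If $v$ is dyadic and $[K_v:\mathbb Q_2]\ge4$, the points which are not regular form a set of measure zero.*

*Proof.* In case (iii) the roots are analytic functions on a small disc. So no point of that disc has a 4-cycle in its Galois group, and Lemma 2.1 applies.

For (i) and (ii), consider the finitely many spaces $\Lambda_g$ of dimension at most $2$. Choose a large prime $\ell$ which is inert in the imaginary quadratic fields attached to those of dimension $2$. For example, take $\ell\equiv-1$ modulo their discriminants. Then every nonzero value of $Q$ on these spaces $\Lambda_g\otimes\mathbb Q_\ell$ has even valuation.

Take a disc as in Lemma 2.4 for $\ell$, and also for $2$ if $v$ is odd. Suppose that a point $z$ of this disc reverses $D$ by means of $g$ and $x$, with $\operatorname{ord}_\ell D$ odd. The $\ell$-adic realization of $x$ has finite orbit, so it lies in $\Lambda_g\otimes\mathbb Q_\ell$. Hence $\dim\Lambda_g\ge3$. In case (ii) this contradicts Lemma 2.5. In case (i) it contradicts Lemma 2.1, since $\Lambda_g\otimes\mathbb Q_2$ embeds in the plane of $V_2(J_z)$ negated by $g$.

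Finally let $n=[K_v:\mathbb Q_2]\ge4$. It suffices to work in a small disc $\mathcal B$ about a point $f_0$ with potentially supersingular reduction. Choose $\mathcal B$ as in Lemmas 2.4 and 2.6. The trivialization of $T_\ell J$ in Lemma 2.4 is then the one given by reduction to $\bar A$, since the two agree at $f_0$. So if $z\in\mathcal B$ reverses some $D$, then $\lambda_x(z)=0$ for a nonzero $x$ in some $\Lambda_g$.

The unit spheres of the finitely many spaces $\Lambda_g\otimes\mathbb Q_2$ are compact. Therefore $f\in\mathcal B\cap K_v^5$ is regular unless it lies in the projection of one of the sets
$$I_g=\{(x,f)\in\mathbb P(\Lambda_g\otimes\mathbb Q_2)\times(\mathcal B\cap K_v^5):\lambda_x(f)=0\}.$$

Let $(x,f)\in I_g$. Since $\lambda_x$ is not identically zero, some partial derivative of $\lambda_x$, possibly of order zero, vanishes at $f$ and has nonzero gradient there. Take a suitable coordinate of this derivative in a fixed $K_v$-basis of the coefficient field. It is a $K_v$-valued function which vanishes at $(x,f)$ and is a submersion there.

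Thus $I_g$ lies in a countable union of $\mathbb Q_2$-analytic manifolds of dimension at most $3+5n-n$. This is less than $5n$, so the projection of $I_g$ has measure zero. ∎

## 4. A reciprocity law for two curves

Let $S$ be a finite set of finite places containing the dyadic ones. For $v\in S$ let $\mathcal N_v$ and $\ell_v$ be as in Theorem 3.3, and put $\mathcal L=\{\ell_v:v\in S\}$. Let $\mathcal A$ be the set of $f\in O^5$ with $\Delta(f)\neq0$ such that

- $\operatorname{End}(J_{f,\bar K})=\mathbb Z$;
- $f\in\mathcal N_v$ for all $v\in S$;
- $f$ is separable or nodal modulo every finite $v\notin S$.

For $f\in\mathcal A$ no $\Psi_D(f)$ vanishes. Moreover $m(x)$ is finite for all $x\ne0$, by Grothendieck's existence theorem.

**Theorem 4.1.** *The set $\mathcal A$ is a finite union of classes with the following property. If $f,f'$ lie in one class and $\operatorname{ord}_\ell D$ is odd for all $\ell\in\mathcal L$, then*
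$$\sum_{v\notin S}\Theta_v(f,D)\equiv\sum_{v\notin S}\Theta_v(f',D)\pmod2.\tag{4.1}$$

*Proof.* Classify $f$ by the signs of $\Delta(f)$ at the real places and by the character
$$c\longmapsto\prod_{v\notin S,\ v\mid\Delta(f)}\Big(\frac{c(\bar f)}v\Big)^{\operatorname{ord}_v\Delta(f)}$$
of the finite group $\mathcal G$. Hilbert reciprocity gives
$$\prod_v\beta_v(f,D)=1=\prod_v\beta_v(f',D).$$
The factors at $S$ agree by Theorem 3.3. By Theorem 3.2 the archimedean factors agree, and so do the products over the nodal places outside $S$. Theorem 3.1 evaluates the remaining factors. ∎

Call an odd prime $p\notin\mathcal L$ a *test prime* for $f$ if the following conditions hold.

- The prime $p$ splits completely in $K$, and exactly one place $v$ above $p$ is active for $f$.
- Every $\ell\in\mathcal L$ splits in the quadratic field of $M_v$.
- The form $\lambda$ of (3.2) vanishes at no nonzero isotropic vector of $M_v\otimes\mathbb Q_p$.

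**Theorem 4.2.** *Let $f,f'$ lie in one class, and suppose that each has only finitely many active places. Then every test prime for $f$ lies below a place of $S$ or an active place of $f'$.*

*Proof.* Suppose that $p$ is a test prime which does not. List the lattices at the active places of $f$ and of $f'$ outside $S$ as $M_0,\dots,M_d$, with $M_0$ the one above $p$. Write $m_i$, $\Theta_i$ and $p_i$ for the corresponding functions and residue characteristics. Then $p_i\ne p$ for $i\ge1$. We construct a $D$ that violates (4.1).

*Multiplication by a prime.* View $M_i$ as a lattice in an imaginary quadratic field $k_i$, with $Q$ a multiple of the norm. Let $E$ be a sufficiently divisible positive integer, divisible in particular by $8$ and by all $\ell\in\mathcal L$.

Let $r=\alpha\bar\alpha$ be a prime not dividing $ED_0$, where $\alpha\in O_{k_i}$ and $\alpha\equiv1\pmod E$. A vector of $M_i$ with $Q=rD_0$ is divisible by exactly one of $\alpha,\bar\alpha$. Both act trivially on $M_i/8M_i$, so they preserve admissibility. Hence
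$$\Theta_i(rD_0)=\sum_{\substack{\pm y\in M_i\ \text{admissible}\\Q(y)=D_0}}\big(m_i(\alpha y)+m_i(\bar\alpha y)\big).\tag{4.2}$$

Let $\Omega_N$ be the compositum of $k_0$ and the ray class fields of the $k_i$ modulo $Ep_i^N$, for $i\ge1$. It is Galois over $\mathbb Q$. Suppose that $N$ is large in terms of $D_0$ and that $r$ splits completely in $\Omega_N$. Then (3.1) and (4.2) show that $\Theta_i(rD_0)$ is even for every $i\ge1$.

*The freedom at $p$.* Since $p_i\neq p$ for $i\ge1$, the ramification index of $p$ in $\Omega_N$ is bounded independently of $N$. So there is a subgroup
$$\mathcal U=1+p^h(O_{k_0}\otimes\mathbb Z_p),\qquad h>\operatorname{ord}_pE,$$
independent of $N$, which has trivial Artin symbol on every abelian subextension of $\Omega_N/k_0$.

Apply Chebotarev's theorem to the compositum of $\Omega_N$ with the ray class fields of $k_0$ modulo $Ep^j$. It gives infinitely many primes $r=\alpha\bar\alpha$ that split completely in $\Omega_N$, with $\alpha\in O_{k_0}$, $\alpha\equiv1\pmod E$, and $\alpha$ in any prescribed nonempty open subset of $\mathcal U$.

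*The choice of $D_0$.* The kernel of $\lambda$ is a line $\mathbb Q_pw$, with $w\in M_0\otimes\mathbb Z_p$. Since $w$ is not isotropic, it is invertible in $k_0\otimes\mathbb Q_p$. The line contains no nonzero element of $k_0$, because $m_0$ is finite on nonzero vectors of $M_0$.

For $\ell\in\mathcal L$ the plane $M_0\otimes\mathbb Q_\ell$ is hyperbolic. By the Chinese remainder theorem we can therefore choose an admissible $y_0\in M_0$ such that $\operatorname{ord}_\ell Q(y_0)$ is odd for all $\ell\in\mathcal L$ and $u=w/y_0$ lies in $\mathcal U$. Put $D_0=Q(y_0)$.

*The parity at $p$.* Using (3.2), regard the right side of (4.2) for $i=0$ as a function of $\alpha\in\mathcal U$. At $\alpha=u$ the term $m_0(\alpha y_0)$ is infinite. We claim that all other terms are finite there.

If $uy\in\mathbb Q_pw$, then $y=\pm y_0$. If $\bar uy\in\mathbb Q_pw$, comparing norms gives $\bar uy=\pm uy_0$. Then $w/\bar w=\pm y/\bar y_0$ is an element of $k_0$ of norm one. By Hilbert's Theorem 90 the line $\mathbb Q_pw$ would contain a nonzero element of $k_0$. This proves the claim.

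Near $u$ the other terms are therefore constant, while $m_0(\alpha y_0)$ takes every large value. So the sum is odd on a nonempty open subset of $\mathcal U$. Choose $N$ large, and then choose $r$ with $\alpha$ in this subset. For $D=rD_0$ the sum $\sum_i\Theta_i(D)$ is odd, contrary to (4.1). ∎

## 5. Primes with $t_v(f)=0$

**Lemma 5.1.** *Let $\mathcal L$ be a finite set of primes $\ell\ge5$, and let $P>0$. Almost all $f\in O^5$ have a test prime greater than $P$.*

*Proof.* Put $N=\prod_{\ell\in\mathcal L}\ell$, and let $p$ be a large prime. Implied constants below depend only on $\mathcal L$ and $K$. We first construct $\gg p^4$ suitable quintics over $\mathbb F_p$.

Let $\theta\in\mathbb F_{p^2}$ be such that $\theta+\theta^p\ne1$ and $\theta(\theta-1)$ is a nonsquare. Let $\iota\in\mathbb F_{p^2}^\times$ satisfy $\iota^p=-\iota$. Write $\iota(\theta-\frac12)=e_0+e_1$, with $e_0\in\mathbb F_p$ and $e_1^p=-e_1\ne0$. Put
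$$c=e_1^2/4,\qquad h(Z)=(Z+e_0)^2-\iota^2/4,\qquad \bar f=X^3h(X+c/X).$$
Then $c$ is a nonsquare in $\mathbb F_p$, and $h$ is irreducible.

Let $\zeta$ be a root of $h$. The norm of $\zeta^2-4c$ equals the norm of $h(e_1)=\iota^2\theta(\theta-1)$, so $\zeta^2-4c$ is a nonsquare in $\mathbb F_{p^2}$. Hence $\bar f/X$ is an irreducible quartic, and $\pi$ acts as a 4-cycle.

The curve $C_{\bar f}$ has the involution
$$\sigma(X,Y)=(c/X,\ c\sqrt c\,Y/X^3).$$
Since $c$ is a nonsquare, $\pi$ negates $\sigma\in L(J_{\bar f})$.

On $J_{\bar f}[2]$ the element $\nu=\pi+1$ is nilpotent with a single Jordan block. There $\sigma$ is an involution commuting with $\nu$, so it is one of $1+\nu^2$, $1+\nu^3$ and $1+\nu^2+\nu^3$. The first is $\pi^2$ and the second is a transposition, whereas $\sigma$ fixes no Weierstrass point. So $\sigma=1+\nu^2+\nu^3$.

Put $s=\pi-\pi^\dagger$. It acts on $J_{\bar f}[2]$ as $\nu^2+\nu^3$. Thus $\sigma(1+s)\in L(J_{\bar f})$ is congruent to $1$ modulo $2$ and is negated by $\pi$. By Lemma 2.1(ii) it is admissible. So any place with this reduction is active.

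Over $\mathbb F_{p^2}$ the Jacobian is isogenous to the product of the conjugate curves $Y^2=(Z\mp e_1)h(Z)$. The first is the twist by $\iota$ of
$$Y^2=X(X-1)(X-\theta).$$
If $t$ is the trace of this twist, then $s^2=t-2p$. Twisting by $\iota$ multiplies the trace by a sign depending only on $p$.

The Legendre family has geometric monodromy $\mathrm{SL}_2(\mathbb Z/N)$ modulo $N$ by [I]. This group has no quotient of order two, so the corresponding cover is geometrically independent of $\sqrt{\theta(\theta-1)}$. By Chebotarev's theorem for function fields, $\gg p^2$ of our $\theta$ give $t-2p\equiv1\pmod N$. For these $\theta$, every $\ell\in\mathcal L$ splits in $\mathbb Q(s)$.

The map $(\theta,\iota)\mapsto\bar f$ is at most four to one, and $0$ is the only rational root of $\bar f$. Varying $\iota$ and translating $X$ therefore gives $\gg p^4$ quintics.

For each of them, $M_v\otimes\mathbb Q_p$ has at most two isotropic lines. By Lemma 2.6, the lifts $f\in\mathbb Z_p^5$ for which $\lambda$ vanishes on one of these lines form a closed set of measure zero.

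Now let $p$ split completely in $K$. Impose the above conditions at one place above $p$. At the other places above $p$, require $\Delta(f)$ to be a nonzero square modulo the place. Each such requirement has measure $\frac12(1-p^{-1})$ and makes the place inactive.

Thus $p$ is a test prime on a compact open subset of $\prod_{v\mid p}O_v^5$ of measure $\gg1/p$. These conditions are independent for distinct $p$, by the Chinese remainder theorem. The sum of $1/p$ over the completely split primes diverges, and the lemma follows. ∎

**Theorem 5.1.** *For each dyadic $v$ let $\mathcal C_v\subset O_v^5$ be a compact set whose points are regular outside a set of measure zero. Then the $f\in O^5$ which lie in every $\mathcal C_v$ and have only finitely many active places form a set of density zero.*

*Proof.* Call this set $\mathcal F$, and let $\varepsilon>0$. By Lemma 2.7 we can choose $S$ so that, outside a set of upper density less than $\varepsilon$, every $f$ has $\operatorname{End}(J_{f,\bar K})=\mathbb Z$ and is separable or nodal at all finite $v\notin S$.

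For odd $v\in S$ put $\mathcal C_v=O_v^5$. By Theorem 3.4 and the hypothesis, almost every point of each $\mathcal C_v$ is regular. So finitely many neighbourhoods from Theorem 3.3 cover $\mathcal C_v$ up to a compact set of measure less than $\varepsilon/\#S$.

Apart from a set of upper density less than $2\varepsilon$, the set $\mathcal F$ is thus covered by finitely many sets $\mathcal A$ as in Section 4. It is therefore covered by finitely many of the classes in Theorem 4.1.

Take a class that meets $\mathcal F$, and fix $f'$ in the intersection. By Theorem 4.2, the test primes of all $f\in\mathcal F$ in this class are bounded in terms of $S$ and $f'$. By Lemma 5.1 these $f$ have density zero. Hence $\mathcal F$ has upper density at most $2\varepsilon$. ∎

**Corollary 5.1.** *Suppose that $[K_v:\mathbb Q_2]\ge4$ for every dyadic $v$. Then for almost all $f\in O^5$ there are infinitely many $v$ such that*
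$$\#C_f(\mathbb F_v)=\#\mathbb F_v+1$$
*and $f$ has an irreducible quartic factor modulo $v$.*

*Proof.* By Theorem 3.4 we may take $\mathcal C_v=O_v^5$ in Theorem 5.1. Every active place has both properties. ∎

**Corollary 5.2.** *For any number field $K$, the same conclusion holds for almost all $f$ satisfying the condition in (1.2).*

*Proof.* At a dyadic place of degree at least $4$ take $\mathcal C_v=O_v^5$. At the other dyadic places, remove from $O_v^5$ those $f$ with $\Delta(f)\ne0$ which have both potentially supersingular reduction and a 4-cycle in the local Galois group. The removed set is open, by Lemma 2.6 and Krasner's lemma. The remaining points with $\Delta\ne0$ are regular by Theorem 3.4. Now apply Theorem 5.1. ∎

This proves (1.1)–(1.3).

**Remark 5.1.** The dyadic condition enters only through Theorem 3.4. When it fails, a space $\Lambda_g$ of dimension four may contribute, and we cannot compare the dyadic symbols of two nearby curves. We expect that Corollary 5.1 holds over every number field.
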